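\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\newcommand\eps{\varepsilon}
\newcommand\Expect[2]{\mathop{\mathbb{E}}_{#1}\left[ {#2} \right]}
\newcommand\norm[1]{\left\| {#1} \right\|_1}
\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}

\title{Simple Monotonicity Testers via Hypercube Restrictions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Braverman, Khot, Kindler and Minzer proved that monotonicity of Boolean functions can be tested with
  $\tilde{O}(\sqrt{n}/\eps^2)$ queries on the $p$-biased cube and with $\tilde{O}(\sqrt{n}m^3/\eps^2)$ queries on the hypergrid $[m]^n$.
  We give a short proof of both theorems, the second in a stronger form. We obtain non-adaptive, one-sided testers that make:
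  \begin{enumerate}
    \item $\tilde{O}(\sqrt{n}/\eps^2)$ queries on the $p$-biased cube, uniformly in $p\in(0,1)$.
    \item $\tilde{O}(\sqrt{n}\log^2 m/\eps^2)$ queries on $[m]^n$.
  \end{enumerate}
  The accompanying directed isoperimetric inequalities follow as well. Like the original proof, ours is a reduction to the uniform Boolean
  hypercube, and it uses no other outside result. A known domain reduction theorem then removes the factor $\log^2 m$.

  Instead of embedding the hypergrid in a larger cube, we partition it into subcubes in $2\lceil\log m\rceil$ explicit ways. We show that a function
  that is close to monotone on the subcubes of each partition is close to monotone. The proof repairs the function by replacing
  pairs of values that are out of order with their average.
\end{abstract}

\section{Introduction}
Write $[m]=\{0,\ldots,m-1\}$, where $m\geq 2$, and order $[m]^n$ coordinatewise. A real-valued function $f$ on $[m]^n$ is \emph{monotone} if it has no
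\emph{violation}, that is, no pair $x\leq y$ with $f(x)>f(y)$. For a Boolean function $f$ and a distribution $\mu$ on its domain, put
\[
  \eps(f;\mu)=\min_{h\text{ Boolean and monotone}}\ \Pr_{x\sim\mu}[f(x)\neq h(x)].
\]
We write $\eps(f)$ when $\mu$ is uniform, and call $f$ \emph{$\eps$-far} from monotone when this quantity is at least $\eps$.
In this paper a \emph{tester} is a randomized algorithm that chooses all its queries in advance, never rejects a monotone function,
and rejects each $\eps$-far function with probability at least $2/3$.
The $p$-biased measure $\mu_p^{\otimes n}$ on $\{0,1\}^n$ sets each coordinate to $1$ independently with probability $p$.
Logarithms are to base $2$, and $\tilde{O}$ hides powers of $\log(n/\eps)$ but no dependence on $m$ or $p$.

\subsection{Prior Works}
On the uniform hypercube, the edge tester of~\cite{GGLRS} uses $O(n/\eps)$ queries. After improvements in~\cite{CS16,CST14},
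Khot, Minzer and Safra~\cite{KMS18} reached $\tilde{O}(\sqrt{n}/\eps^2)$ by way of a directed form of Talagrand's isoperimetric inequality,
later sharpened in~\cite{PRW22}. For constant $\eps$, non-adaptive algorithms need $\tilde{\Omega}(\sqrt{n})$ queries~\cite{CWX17}.

On the hypergrid, the dependence on $n$ was first nearly linear~\cite{DGLRRS} and then about $n^{5/6}$~\cite{BCS18,BCS20}.
We know of three proofs that reach the exponent $1/2$.
Braverman, Khot, Kindler and Minzer~\cite{BKKM} obtained $\tilde{O}(\sqrt{n}m^3/\eps^2)$ queries by embedding $[m]$ into a cube of dimension about $m^6$.
The embedding comes from almost perfect monotone matchings, which they find using the Kruskal--Katona theorem, sparse approximations of
families with small shadow, and a probabilistic verification of Hall's condition. A separate embedding handles the $p$-biased cube.
Independently, Black, Chakrabarty and Seshadhri~\cite{BCS23a} obtained $\tilde{O}(\sqrt{n}m/\eps^2)$ queries, up to powers of $\log m$, by extending both the
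isoperimetric theorem and the random walk analysis of~\cite{KMS18} to the hypergrid.
In~\cite{BCS23b} they built on that isoperimetric theorem, with a new analysis of coordinated walks, to get $n^{1/2+O(1/\log\log n)}/\eps^2$ queries for every $m$.

\subsection{Main Results}
We prove the three main theorems of~\cite{BKKM}. The first is unchanged.
\begin{thm}\label{thm:biased}
  Whatever the value of $p\in(0,1)$, monotonicity over $(\{0,1\}^n,\mu_p^{\otimes n})$ has a tester with $\tilde{O}(\sqrt{n}/\eps^2)$ queries.
\end{thm}

In the second, $\log^2 m$ takes the place of $m^3$.
\begin{thm}\label{thm:grid}
  Monotonicity over $[m]^n$ with the uniform measure has a tester with $\tilde{O}(\sqrt{n}\log^2 m/\eps^2)$ queries.
\end{thm}
It was pointed out in~\cite{BCS20} that a bound of this form would yield one that is independent of $m$. We record the resulting
$\tilde{O}(\sqrt{n}/\eps^2)$ tester in Corollary~\ref{cor:no_m}. It replaces the $n^{o(1)}$ factor of~\cite{BCS23b} with a polylogarithmic one, which to our knowledge is new.

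For the third, let $s_f^-(x)$ be the number of directions $i$ such that $x$ forms a violation with some point that differs from $x$ in coordinate $i$ alone.
\begin{thm}\label{thm:iso}
  Every $f\colon[m]^n\to\{0,1\}$ satisfies
  \[
    \Expect{x\in[m]^n}{\sqrt{s_f^-(x)}}\geq\Omega\left(\frac{\eps(f)}{\log m}\right).
  \]
\end{thm}
The denominator in~\cite{BKKM} is $m^3\log^2(mn/\eps)$. The bound stated here was first proved in~\cite{BCS23a}.
The $p$-biased counterpart is contained in Theorem~\ref{thm:iso_product}.

\subsection{Our Technique}
We use neither the hypercube embeddings of~\cite{BKKM} nor the matching theorem behind them. We work with cubes that already lie inside the hypergrid.
\begin{definition}\label{def:cubes}
  A \emph{matching} $M$ on $[m]$ is a set of disjoint pairs $(a,b)$ with $a<b$. It partitions $[m]$ into blocks, namely its pairs and the unmatched singletons.
  An \emph{$M$-cube} is a product of $n$ blocks. The $M$-cubes partition $[m]^n$, and we denote by $C_M(x)$ the one that contains $x$.
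  For $f\colon[m]^n\to\{0,1\}$, let
  \[
    \eps_M(f)=\Expect{x\in[m]^n}{\eps\left(f|_{C_M(x)}\right)}.
  \]
\end{definition}
As an ordered set, each $M$-cube is a copy of $\{0,1\}^d$ for some $0\leq d\leq n$. The number $\eps_M(f)$ is the least fraction of the values of $f$ that must be changed to make
it monotone on each $M$-cube separately.

Set $\ell=\lceil\log m\rceil$. For each \emph{gap} $t\in\{1,2,4,\ldots,2^{\ell-1}\}$ and \emph{parity} $c\in\{0,1\}$, let
\[
  M_{t,c}=\left\{(a,a+t)\;:\;0\leq a<m-t,\ \ \lfloor a/t\rfloor\equiv c \pmod 2\right\}.
\]
This is a matching, because adding $t$ to $a$ changes the parity of $\lfloor a/t\rfloor$. Such matchings are familiar from earlier hypergrid
testers~\cite{CS13,BCS18}. Our contribution is the following inequality, proved from first principles in Section~\ref{sec:averaging}.
\begin{thm}\label{thm:restriction}
  Every $f\colon[m]^n\to\{0,1\}$ satisfies
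  \[
    \eps(f)\leq 2\sum_{t,c}\eps_{M_{t,c}}(f).
  \]
\end{thm}

Define a \emph{random cube} to be $C=C_{M_{t,c}}(x)$, where $t$, $c$ and $x\in[m]^n$ are uniform and independent.
The sum above has $2\ell$ terms, so the theorem says that
\begin{equation}\label{eq:random_cube}
  \Expect{C}{\eps(f|_C)}\geq\frac{\eps(f)}{4\ell}.
\end{equation}
Results about the uniform hypercube now transfer at once. We need two of them. The first is the path tester, in the form that is also used in~\cite{BKKM}.
\begin{thm}[\cite{KMS18}]\label{thm:KMS}
  There is an absolute constant $K\geq 1$ such that the following holds with $Q(d)=K\sqrt{d}\log^K(2d)$.
  For each $d\geq 1$ there is a distribution over pairs $x\leq y$ in $\{0,1\}^d$ under which every $g\colon\{0,1\}^d\to\{0,1\}$
  has\footnote{No factor of $\log(1/\eps(g))$ is needed. The range $\eps(g)\leq 1/\sqrt{d}$ is covered by mixing in the edge test of~\cite{GGLRS},
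  which finds a violation with probability at least $\eps(g)/d$.}
  \[
    \Pr[g(x)>g(y)]\geq \eps(g)^2/Q(d).
  \]
\end{thm}

\begin{lemma}\label{lem:pair}
  There is a distribution over pairs $x\leq y$ in $[m]^n$ under which every $f\colon[m]^n\to\{0,1\}$ has
  \[
    \Pr[f(x)>f(y)]\geq\frac{\eps(f)^2}{16\,\ell^2\,Q(n)}.
  \]
\end{lemma}
\begin{proof}
  Pick a random cube $C$ and draw the pair from $C$ according to Theorem~\ref{thm:KMS}. If $C$ is a single point, then $\eps(f|_C)=0$ and we take $x=y$.
  Since $Q$ is increasing, the pair is a violation with probability at least
  $\mathbb{E}[\eps(f|_C)^2]/Q(n)\geq\mathbb{E}[\eps(f|_C)]^2/Q(n)$. Now apply~\eqref{eq:random_cube}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
  Query $\lceil 32\,\ell^2Q(n)/\eps^2\rceil$ independent pairs from Lemma~\ref{lem:pair}, and reject if one of them is a violation.
  A monotone function is never rejected, and an $\eps$-far function is accepted with probability at most $e^{-2}<1/3$.
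\end{proof}

The second result is the directed Talagrand inequality of~\cite{KMS18}, with the logarithmic loss removed by Pallavoor, Raskhodnikova and Waingarten.
\begin{thm}[\cite{KMS18,PRW22}]\label{thm:PRW}
  There is an absolute constant $\kappa\in(0,1]$ such that $\mathbb{E}_x\big[\sqrt{s_g^-(x)}\,\big]\geq\kappa\,\eps(g)$ for all $d$ and all $g\colon\{0,1\}^d\to\{0,1\}$,
  where $x$ is uniform.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
  A uniform point $x$ of a random cube $C$ is uniform in $[m]^n$, and $s_f^-(x)\geq s_{f|_C}^-(x)$. By Theorem~\ref{thm:PRW} and~\eqref{eq:random_cube},
  \begin{equation}\label{eq:iso}
    \Expect{x\in[m]^n}{\sqrt{s_f^-(x)}}
    \geq\Expect{C}{\Expect{x\in C}{\sqrt{s_{f|_C}^-(x)}}}
    \geq\kappa\,\Expect{C}{\eps(f|_C)}
    \geq\frac{\kappa\,\eps(f)}{4\ell},
  \end{equation}
  as claimed.
\end{proof}

\section{Elementary Reductions Between Domains}\label{sec:reductions}
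Here we deduce Theorem~\ref{thm:biased}. Nothing in this section is used in the proof of Theorem~\ref{thm:restriction}.

\subsection{From $p$-biased Cubes to the Hypergrid}
Since the side length of the grid costs only a logarithm, we can imitate any product measure by duplicating values. The $p$-biased cube is the case $m=2$ of the next lemma.
The choice of random representatives in its proof follows~\cite{BKKM}.
\begin{lemma}\label{lem:duplicate}
  Let $\mu=\mu_1\times\cdots\times\mu_n$ be a product distribution on $[m]^n$, and let $N\geq 2mn$ be an integer. There is an order-preserving map
  $\phi\colon[N]^n\to[m]^n$ such that for every $f\colon[m]^n\to\{0,1\}$, the function $g=f\circ\phi$ satisfies
  \[
    \eps(g)\geq\frac{\eps(f;\mu)}{2}
    \qquad\text{and}\qquad
    \Expect{y\in[N]^n}{\sqrt{s_g^-(y)}}\leq\Expect{x\sim\mu}{\sqrt{s_f^-(x)}}+\frac{mn^{3/2}}{N}.
  \]
\end{lemma}
\begin{proof}
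  For each $i$, the $m$ numbers $\lfloor(N-m)\mu_i(a)\rfloor+1$ sum to at most $N$. So we can cut $[N]$ into consecutive nonempty intervals
  $I_{i,0},\ldots,I_{i,m-1}$ with $|I_{i,a}|\geq(N-m)\mu_i(a)$. Set $\phi(y)_i=a$ when $y_i\in I_{i,a}$.
  Let $\nu$ be the distribution of $\phi(y)$ for uniform $y$, and let $\gamma=mn/N\leq 1/2$. Then, pointwise,
  \[
    \nu\geq(1-m/N)^n\mu\geq(1-\gamma)\mu.
  \]

  Let $h$ be a monotone Boolean function closest to $g$. Choose $\psi_i(a)\in I_{i,a}$ uniformly and independently, and put
  $\psi(x)=(\psi_1(x_1),\ldots,\psi_n(x_n))$. Then $h\circ\psi$ is monotone and $g\circ\psi=f$. For $x\sim\nu$ independent of $\psi$, the point $\psi(x)$ is uniform in $[N]^n$. Hence
  \[
    \eps(g)=\Expect{\psi}{\Pr_{x\sim\nu}\left[f(x)\neq h(\psi(x))\right]}\geq\eps(f;\nu)\geq\eps(f;\mu)/2.
  \]

  For the second claim, $\phi$ sends a violation of $g$ in direction $i$ to a violation of $f$ in direction $i$, so $s_g^-(y)\leq s_f^-(\phi(y))$.
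  Also, $\nu-(1-\gamma)\mu$ is a nonnegative measure of mass $\gamma$, and $s_f^-\leq n$. Thus the mean of $\sqrt{s_f^-}$ under $\nu$ exceeds its mean under $\mu$ by at most $\gamma\sqrt{n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:biased}]
  Apply Lemma~\ref{lem:duplicate} with $m=2$, $\mu=\mu_p^{\otimes n}$ and $N=4n$, and run the tester of Theorem~\ref{thm:grid} on $g$ with parameter $\eps/2$.
  Each query to $g$ is one query to $f$. If $f$ is monotone then so is $g$, and if $f$ is $\eps$-far then $g$ is $\eps/2$-far.
\end{proof}

The same lemma transfers the isoperimetric inequality. For the $p$-biased cube,~\cite{BKKM} has the bound $\Omega(\eps/\log^2(n/\eps))$.
\begin{thm}\label{thm:iso_product}
  Let $\mu$ be a product distribution on $[m]^n$, and let $f\colon[m]^n\to\{0,1\}$ have $\eps(f;\mu)\geq\eps>0$. Then
  \[
    \Expect{x\sim\mu}{\sqrt{s_f^-(x)}}\geq\Omega\left(\frac{\eps}{\log(mn/\eps)}\right).
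  \]
\end{thm}
\begin{proof}
  Let $N$ be the least power of $2$ with $\sqrt{N}\geq 16mn^{3/2}/(\kappa\eps)$. Then $N\geq 2mn$ and $\log N\leq\sqrt{N}$.
  By Lemma~\ref{lem:duplicate}, and by~\eqref{eq:iso} applied to $g$, the expectation is at least
  \[
    \frac{\kappa\eps}{8\log N}-\frac{mn^{3/2}}{N}\geq\frac{\kappa\eps}{8\log N}-\frac{\kappa\eps}{16\sqrt{N}}\geq\frac{\kappa\eps}{16\log N}.\qedhere
  \]
\end{proof}

\subsection{Removing the Dependence on $m$}
This subsection goes beyond the results of~\cite{BKKM}, and it is the only place where we use the following domain reduction theorem.
\begin{thm}[{\cite[Theorem 1.3]{BCS20}}]\label{thm:domain}
  There is an absolute constant $B\geq 1$ such that the following holds for all $g\colon[N]^n\to\{0,1\}$ and $k\geq 1$.
  In each coordinate, draw $k$ independent uniform elements of $[N]$ and sort them, keeping repetitions. Let $g'\colon[k]^n\to\{0,1\}$ be the restriction of $g$ to the resulting grid.
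  Then $\mathbb{E}[\eps(g')]\geq\eps(g)-Bn/k^{1/7}$.
\end{thm}

\begin{corollary}\label{cor:no_m}
  For every $m$ and every given product distribution $\mu$ on $[m]^n$, monotonicity over $([m]^n,\mu)$ has a tester with $\tilde{O}(\sqrt{n}/\eps^2)$ queries.
\end{corollary}
\begin{proof}
  Pass from $f$ to $g$ by Lemma~\ref{lem:duplicate}, draw $g'$ with $k=\lceil(4Bn/\eps)^7\rceil$, and query $g'$ on one pair from Lemma~\ref{lem:pair}.
  If $f$ is monotone then so is $g'$. If $f$ is $\eps$-far then $\mathbb{E}[\eps(g')]\geq\eps/4$, so by convexity the pair is a violation with probability at least
  $\eps^2/(256\lceil\log k\rceil^2Q(n))$. Repeat the whole experiment independently, as in the proof of Theorem~\ref{thm:grid}.
\end{proof}

\section{Constructing a Monotone Approximation by Averaging}\label{sec:averaging}
\subsection{Theorem~\ref{thm:restriction}: Proof Overview}
We turn $f$ into a monotone function with values in $[0,1]$, and round it at the end. There is one pass for each matching $M_{t,c}$, from the largest gap to the smallest.
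A pass goes through the $n$ directions in turn, and whenever two matched values are out of order it replaces both with their average.
We need two facts. First, the pass for $M$ increases the $L^1$ distance from $f$ by at most $2\eps_M(f)$, whatever the earlier passes did.
Second, a function that is in order at gap $2t$ is in order at gap $t$ after two passes.

The second fact is the reason for averaging rather than swapping. The sequence $(0,1,0,1,0,1)$ is in order at gap $2$ and along $M_{1,0}$.
Swapping along $M_{1,1}$ gives $(0,0,1,0,1,1)$, and longer alternating sequences need linearly many such passes.
Averaging gives $(0,\frac12,\frac12,\frac12,\frac12,1)$, which is already monotone.

Several ingredients are borrowed. Repairing one direction at a time goes back to~\cite{GGLRS,DGLRRS}, and comparisons between the cost of such a repair and the
distance to monotonicity appear in~\cite{FR10,KMS18}. Shrinking the gap in a bounded number of passes is the idea of Pratt's Shellsort network~\cite{Pratt}, and
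a different decomposition into $\log m$ scales is used in~\cite{BCS23a}. Averaging operators were used for Lipschitz testing in~\cite{JR13}, and a continuous relative of ours
is the directed heat flow of~\cite{Fer24}. Lemma~\ref{lem:contract} is an instance of an observation of Crandall and Tartar~\cite{CT80}, and the final rounding is standard in $L^1$ testing~\cite{BRY14}.
We prove everything that we use.

\subsection{The Averaging Operators}
Define $\alpha\colon[0,1]^2\to[0,1]^2$ by
\[
  \alpha(y,z)=\left(\min\left\{y,\frac{y+z}{2}\right\},\ \max\left\{z,\frac{y+z}{2}\right\}\right).
\]
It fixes $(y,z)$ if $y\leq z$, and otherwise replaces both entries with their average. In particular it preserves the sum of the entries. The formula shows that it is also
\emph{order-preserving}: increasing an input does not decrease either output.

A \emph{line in direction $i$} of a function $F\colon[m]^n\to[0,1]$ is a vector in $[0,1]^m$ obtained by fixing every coordinate except the $i$th.
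\begin{definition}
  Let $M$ be a matching on $[m]$. For $u\in[0,1]^m$, the vector $A_Mu$ is obtained by replacing $(u_a,u_b)$ with $\alpha(u_a,u_b)$ for every $(a,b)\in M$.
  For $F\colon[m]^n\to[0,1]$, the function $T_MF$ is obtained in $n$ consecutive steps, where step $i$ applies $A_M$ to every line in direction $i$.
\end{definition}
Both operators inherit the two properties of $\alpha$. In particular $\mathbb{E}[T_MF]=\mathbb{E}[F]$, and if $F\leq G$ pointwise then $T_MF\leq T_MG$ pointwise.
In this section expectations over $[m]^n$ are uniform, and $\norm{F}=\mathbb{E}[|F|]$.
\begin{lemma}\label{lem:contract}
  All $F,G\colon[m]^n\to[0,1]$ satisfy $\norm{T_MF-T_MG}\leq\norm{F-G}$.
\end{lemma}
\begin{proof}
  Let $H=\max\{F,G\}$. Then $T_MH$ lies above both $T_MF$ and $T_MG$, so
  \begin{align*}
    \norm{T_MF-T_MG}&\leq\mathbb{E}[T_MH-T_MF]+\mathbb{E}[T_MH-T_MG]\\
    &=\mathbb{E}[H-F]+\mathbb{E}[H-G]=\norm{F-G}.\qedhere
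  \end{align*}
\end{proof}

This bounds the cost of one pass.
\begin{lemma}\label{lem:cost}
  All $f\colon[m]^n\to\{0,1\}$ and $F\colon[m]^n\to[0,1]$ satisfy $\norm{T_MF-f}\leq\norm{F-f}+2\eps_M(f)$.
\end{lemma}
\begin{proof}
  On each $M$-cube, replace $f$ with a closest monotone Boolean function on that cube. The resulting function $g$ has $\norm{f-g}=\eps_M(f)$.
  Each pair of points that $T_M$ compares is an edge of an $M$-cube, so $T_Mg=g$. By Lemma~\ref{lem:contract},
  \[
    \norm{T_MF-f}\leq\norm{T_MF-T_Mg}+\eps_M(f)\leq\norm{F-g}+\eps_M(f)\leq\norm{F-f}+2\eps_M(f).\qedhere
  \]
\end{proof}

\subsection{Halving the Gap}
Let $R$ be a set of ordered pairs of elements of $[m]$. A vector $u\in[0,1]^m$ \emph{respects} $R$ if $u_a\leq u_b$ for all $(a,b)\in R$. A function on $[m]^n$
respects $R$ if all its lines, in all directions, do. Let
\[
  R_t=\{(a,a+t)\;:\;0\leq a<m-t\}.
\]
Then $R_{2^\ell}$ is empty, a function that respects $R_1$ is monotone, and $R_t=M_{t,0}\cup M_{t,1}$ for every gap $t$. We begin with a single line.
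\begin{lemma}\label{lem:line}
  Let $t$ be a gap and let $u\in[0,1]^m$.
  \begin{enumerate}
    \item If $u$ respects $R_{2t}$, then $A_{M_{t,0}}u$ respects $R_{2t}\cup M_{t,0}$.
    \item If $u$ respects $R_{2t}\cup M_{t,0}$, then $A_{M_{t,1}}u$ respects $R_t$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Every pair involved lies within one residue class modulo $t$. Treating each subsequence $(u_r,u_{r+t},u_{r+2t},\ldots)$ with $0\leq r<t$ separately, we may assume that $t=1$.
  To avoid boundary cases, extend $u$ to $\mathbb{Z}$ with $0$'s on the left and $1$'s on the right, and extend $R_1$, $R_2$ and the two matchings periodically.
  A pair that involves a new position is always in order. So the hypotheses still hold, and the operators act on the old positions as before.

  For the first item, the output respects $M_{1,0}$ by the definition of $\alpha$. For even $a$ we have $(u_a,u_{a+1})\leq(u_{a+2},u_{a+3})$ coordinatewise, and therefore
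  $\alpha(u_a,u_{a+1})\leq\alpha(u_{a+2},u_{a+3})$. Thus the output also respects $R_2$.

  For the second item, let $v=A_{M_{1,1}}u$. It respects $M_{1,1}$, so it remains to show that $v_a\leq v_{a+1}$ for even $a$.
  By hypothesis, $u_{a-1}$ and $u_a$ are both at most $u_{a+1}$, while $u_{a+1}$ and $u_{a+2}$ are both at least $u_a$. Hence
  \[
    v_a=\max\left\{u_a,\frac{u_{a-1}+u_a}{2}\right\}
    \leq\frac{u_a+u_{a+1}}{2}
    \leq\min\left\{u_{a+1},\frac{u_{a+1}+u_{a+2}}{2}\right\}=v_{a+1}.\qedhere
  \]
\end{proof}

The lemma extends to the hypergrid because a step in one direction never spoils an inequality in another.
\begin{lemma}\label{lem:halve}
  Let $t$ be a gap. If $F\colon[m]^n\to[0,1]$ respects $R_{2t}$, then $T_{M_{t,1}}T_{M_{t,0}}F$ respects $R_t$.
\end{lemma}
\begin{proof}
  Fix a direction $i$. Suppose that all lines of some function in direction $i$ respect a pair $(a,b)$. We claim that they still do after a step of any $T_M$ in a direction $j\neq i$.
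  Indeed, fix all coordinates other than $i$ and $j$, and let $u$ and $u'$ be the lines in direction $j$ with $x_i=a$ and $x_i=b$ respectively.
  The assumption says that $u\leq u'$ pointwise. Hence $A_Mu\leq A_Mu'$, which is the claim.

  Now follow the lines in direction $i$ through the $2n$ steps. At the start they respect $R_{2t}$, and by the claim no step in another direction loses a pair that they all respect.
  By Lemma~\ref{lem:line}, they respect $R_{2t}\cup M_{t,0}$ after step $i$ of $T_{M_{t,0}}$, and they respect $R_t$ after step $i$ of $T_{M_{t,1}}$. So they respect $R_t$ at the end.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:restriction}}
Start from $f$, which respects the empty set $R_{2^\ell}$. For $t=2^{\ell-1},\ldots,2,1$ in this order, apply $T_{M_{t,0}}$ and then $T_{M_{t,1}}$.
Let $F\colon[m]^n\to[0,1]$ be the result. By Lemma~\ref{lem:halve}, $F$ respects $R_1$, so it is monotone. Applying Lemma~\ref{lem:cost} once for each pass gives
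\[
  \norm{F-f}\leq 2\sum_{t,c}\eps_{M_{t,c}}(f).
\]
Finally, choose $\theta\in[0,1]$ uniformly and let $h_\theta$ be the indicator of $\{x:F(x)>\theta\}$, which is a monotone Boolean function.
Since $f$ is Boolean, $\Pr_\theta[h_\theta(x)\neq f(x)]=|F(x)-f(x)|$ for every $x$. Therefore
\[
  \eps(f)\leq\Expect{\theta}{\norm{h_\theta-f}}=\norm{F-f}\leq 2\sum_{t,c}\eps_{M_{t,c}}(f),
\]
which proves the theorem.\qed

\end{document}
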